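# The ground-state energy of the ideal anyon gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground-state energy of $N$ ideal anyons in the unit square is $eN^2+O(N^{3/2})$, with the same constant $e$ for Dirichlet and Neumann conditions. This covers abelian anyons and all models coming from unitary braided fusion categories. We characterize when $e>0$, and show that $e$ determines both the Thomas–Fermi theory of the gas and the sharp asymptotic many-anyon Hardy constant. For abelian anyons, $e(\alpha)$ is continuous in the statistics parameter, and $e(\alpha)\sim c_*\alpha$ as $\alpha\downarrow0$. The constant $c_*>4\pi$ is given by a Chern–Simons–Schrödinger variational problem.

## 1. Setting and results

### Setting

Let $\mathcal C_N(\Omega)$ be the space of $N$-point subsets of $\Omega\subset\mathbb R^2$. A finite-dimensional unitary representation $\rho_N$ of the braid group $B_N=\pi_1(\mathcal C_N(\mathbb R^2))$ defines a flat Hermitian bundle. A *state* is an $L^2$-normalized section $\Psi$. We write
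$$T=T[\Psi]=\sum_j\int|\nabla_j\Psi|^2,\qquad \langle g\rangle=\int g|\Psi|^2 .$$

As in [LQ], ideal anyons are defined by closing $T$ on smooth sections that vanish near collisions, so it suffices to prove inequalities for such sections. Collisions have zero capacity. Hence, by truncation, a logarithmic cutoff and mollification, membership in this closure imposes no condition at collisions beyond finite energy.

Let $E_N\le\bar E_N$ be the Neumann and Dirichlet ground-state energies in $Q_0=(0,1)^2$, with $E_0=\bar E_0=0$. In a square $Q$ they are divided by $|Q|$.

A limit $N\to\infty$ requires some compatibility between the $\rho_N$.

**Definition.** A sequence $(\rho_N)_{N\ge1}$ of nonzero representations is a *model* if, for all $m,n$, the representations $\rho_{m+n}|_{B_m\times B_n}$ and $\rho_m\boxtimes\rho_n$ have the same irreducible constituents, ignoring multiplicities.

There are two main examples.

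* **Abelian anyons.** Each generator acts by $\exp(i\pi\alpha)$. Equivalently, $\Psi$ is a symmetric function and $T=\sum_j\|D_j\Psi\|^2$, where
$$D_j=-i\nabla_j+\alpha\sum_{k\ne j}a(x_j-x_k),\qquad a(x)=x^\perp/|x|^2 .$$
The energies are even and 2-periodic in $\alpha$. Bosons have $\alpha=0$ and fermions have $\alpha=1$.
* **Fusion models**, such as Fibonacci and Ising anyons. Here $t$ is a nonzero object of a unitary braided fusion category, and $B_N$ acts on $\bigoplus_c\operatorname{Hom}(c,t^{\otimes N})$, where $c$ runs over the simple objects (total charges). Decomposing $t^{\otimes m}$ and $t^{\otimes n}$ into simple objects verifies the definition.

### Previous results

For $0\le\alpha\le1$, Lundholm and Seiringer [LSe], building on [LSo, LL], proved
$$C_1\alpha\le\liminf E_N/N^2\le\limsup\bar E_N/N^2\le C_2\alpha .$$
Their lower constant tends to $\pi/4$ as $\alpha\to0$, and [LL] gives $\pi$ along $\alpha=1/m$. They point out that even continuity of the limiting energy in $\alpha$ was unknown. Lundholm and Qvarfordt [LQ] proved upper and lower bounds of order $N^2$ for non-abelian anyons whose elementary exchange has no eigenvalue 1. The upper and lower constants in these results do not match.

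Effective theories have been derived for *extended* anyons whose statistics tends to the bosonic [LR, V1] or fermionic [GR] one as $N\to\infty$. For point anyons with $\alpha N$ bounded, Ataei, Girardot and Lundholm [AGL] computed the energy of a trial state, which gives an upper bound. Correggi, Lundholm and Rougerie [CLR] found the thermodynamic limit of a mean-field functional, noting that it need not describe the many-body thermodynamic limit. The recent preprint [GP] concerns almost-bosonic dynamics; I have not been able to compare its text with Section 6.

Finally, let $h_N$ be the best constant in the Hardy inequality on the plane,
$$T\ge h_N\langle W\rangle,\qquad W=\sum_{j<k}|x_j-x_k|^{-2}.$$
For anyons the known lower bounds are of order $N^{-1}$ or $N^{-2}$ [LSo, LQ], and the true behaviour is posed as an open problem in [LQ]. For fermions, $h_N\log N\to4$ was conjectured in [FHLS] and recently proved by Schulz [S] and Visconti [V2].

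### New results

**Theorem A (equation of state).** For every model there are $e\in[0,2\pi^2]$ and $C<\infty$ such that, for all $N$,
$$eN^2-CN^{3/2}\le E_N\le\bar E_N\le eN^2+CN^{3/2}.$$
One has $e>0$ if and only if some $\rho_q$ has no nonzero invariant vector. For fusion models, the same bounds, with the same $e$, hold in each nonzero sector of fixed total charge.

Thus the energy per unit area at density $\varrho$ is $e\varrho^2$. The exponent $3/2$ cannot be lowered, as the two-term Weyl law for fermions shows.

For $v\in H^1(Q_0)$, with $|v|^2$ extended by zero, define
$$\mathcal G[v]=\int_{Q_0}\big|(-i\nabla+a*|v|^2)v\big|^2+2\pi|v|^4,\qquad c_*=\inf_{0\ne v\in H^1_0(Q_0)}\frac{\mathcal G[v]}{\|v\|_2^4}.$$

**Theorem B (the gas near the bosonic point).** For abelian anyons,
$$\lim_{\alpha\downarrow0}\frac{e(\alpha)}{\alpha}=c_*,\qquad\text{and}\qquad 4\pi<c_*<\infty .$$

Here the particles are pointlike and the thermodynamic limit is taken first. This is the anyonic counterpart of the Lieb–Yngvason formula for the dilute Bose gas. It shows that the customary average-field value $2\pi\alpha$ is too small by more than a factor of two for small $\alpha$.

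**Theorem C (continuity).** The function $e(\alpha)$ is continuous on $\mathbb R$. For $\alpha,\alpha'\in[\delta,1]$ with $\delta>0$ and $0<\varepsilon=|\alpha-\alpha'|\le1/2$,
$$|e(\alpha)-e(\alpha')|\le C_\delta\sqrt{\varepsilon\log(1/\varepsilon)} .$$

**Theorem D (Thomas–Fermi theory).** Let $e>0$, and let $V$ be continuous with $V\to+\infty$ at infinity. Then
$$\lim_{N\to\infty}N^{-2}\inf_\Psi\Big(T+N\Big\langle\sum_jV(x_j)\Big\rangle\Big)=\min_{\varrho\ge0,\ \int\varrho=1}\int_{\mathbb R^2}(e\varrho^2+V\varrho).$$
For states within $o(N^2)$ of the infimum, the normalized one-body densities converge weakly to the minimizer.

By scaling, $N$ anyons in the trap $|x|^2$ have ground-state energy $(\frac43\sqrt{e/\pi}+o(1))N^{3/2}$.

**Theorem E (sharp Hardy constant).** If the generator of $B_2$ has no eigenvalue 1 in $\rho_2$, then $h_N\log N\to 2e/\pi$.

We do not obtain closed formulas for $e$ or $c_*$.

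There are two main ideas. First, ordinary smooth localization fails for anyons, because discarded particles leave their fluxes inside the localization region. We localize instead with a random fence that moves to avoid all particles (Section 3). Second, a magnetic identity turns the short-range repulsion of point fluxes into a weakly lower semicontinuous quantity (Section 6).

## 2. Bracketing and local exclusion

The arguments in this section follow [LSe, LQ]. Let $n_Q$ denote the number of particles in $Q$.

**Lemma 1.**

(a) Let $U$ be a bounded simply connected domain. Freeze $N-n$ particles outside $U$. As a function of $n$ particles in $U$, a state is a section of an orthogonal sum of copies of flat subbundles of the $\rho_n$-bundle. In particular, for a square $Q$ and any function $g\ge0$ of the configuration outside $Q$,
$$\int g\sum_{x_j\in Q}|\nabla_j\Psi|^2\ge\frac{\langle gE_{n_Q}\rangle}{|Q|}.\tag{2.1}$$

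(b) Given disjoint squares $Q_i$ and integers $n_i\ge0$, there are compactly supported states with exactly $n_i$ particles in $Q_i$ and energy arbitrarily close to $\sum_i\bar E_{n_i}/|Q_i|$.

*Proof.* (a) Any compact subset of $U$ lies in a closed topological disc in $U$. An isotopy of the plane moves this disc to a round one and the frozen points to standard positions outside it. So the holonomy is conjugate to $\rho_N|_{B_n}$, whose constituents occur in $\rho_n$.

(b) For each $i$, choose a constituent of $\rho_{n_i}$ with Dirichlet energy $\bar E_{n_i}$. Their outer tensor product occurs in $\rho_N|_{\prod B_{n_i}}$, and therefore defines a flat subbundle over $\prod_i\mathcal C_{n_i}(Q_i)$. Take a product of approximate minimizers and extend it by zero. ∎

Write $N=Kn+r$ with $0\le r<n$. Part (b) gives $\bar E_N\le\lceil\sqrt{K+1}\,\rceil^2(K\bar E_n+\bar E_r)$. Consequently
$$e:=\lim_{N\to\infty}\frac{\bar E_N}{N^2}=\inf_{n\ge1}\frac{\bar E_n}{n^2}\le2\pi^2 .\tag{2.2}$$

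If every $\rho_n$ has a nonzero invariant vector, bosonic states are available and $0\le E_N\le\bar E_N\le2\pi^2N$. The bounds of Theorem A then hold with $e=0$.

Assume from now on that $\rho_q$ has no nonzero invariant vector. The same is then true of $\rho_n$ for $n\ge q$.

**Lemma 2.** There is $\kappa\in(0,1]$ with $E_n\ge\kappa n^2$ for all $n\ge q$. In particular $e\ge\kappa$. For abelian anyons with $0<\alpha\le1$ one can take $q=2$ and $\kappa=c_0\alpha$, with $c_0$ universal.

*Proof.* Suppose $E_n=0$. Along a minimizing sequence, $|\Psi|$ tends to a nonzero constant, by the diamagnetic and Poincaré inequalities. By Rellich's theorem a subsequence of the sections converges locally to a nonzero parallel section, which gives an invariant vector. Hence $E_n>0$ for $n\ge q$.

Let $c=\min_{q\le n<4q}E_n/n$. Splitting $Q_0$ into four squares gives $E_n\ge4\min_{n/4\le m\le n}E_m$. For $n\ge4q$ the minimum cannot occur at $m=n$, because $E_n>0$. By induction, $E_n\ge cn$ for $n\ge q$.

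Thus $E_n\ge c(n-q)$ for all $n$, and splitting into $k^2$ squares gives $E_n\ge ck^2(n-qk^2)$. For $n\ge2q$ take $k=\lfloor\sqrt{n/2q}\rfloor$. This gives $\kappa=\min\{1,c/16q\}$, which also works for $q\le n<2q$.

In the abelian case, start instead from the bound $E_n\ge\mathrm{const}\cdot\alpha n$ for $n\ge2$, proved in [LSe]. ∎

In Sections 3–5, constants $C$ depend only on $\kappa$ and $q$ unless stated otherwise.

## 3. Proof of Theorem A

For $\mu>0$ put
$$F(\mu)=\inf_n(E_n-\mu n),\qquad\bar F(\mu)=\inf_n(\bar E_n-\mu n).$$
Then
$$F(\mu)\le-\frac{\mu^2}{4e}\le\bar F(\mu)\le0.\tag{3.1}$$
The middle inequality follows from (2.2). For the first, (2.1) gives $\bar E_N\ge k^2(\mu N+k^2F(\mu))$. Take $N=\lfloor k^2\mu/2e\rfloor$, divide by $k^4$ and let $k\to\infty$.

The main step is the reverse comparison.

**Proposition 3.** $\bar F(\mu)\le F(\mu)+C(1+\mu)^{3/2}$.

*Proof.* Rescale $Q_0$ to $\Lambda=(0,L)^2$ with $L=\lceil\sqrt\mu\,\rceil$. Put $\mu'=\mu/L^2\le1$ and $\bar f=\bar F(\mu)/L^2$. We must show that every $N$-particle Neumann state in $\Lambda$ satisfies
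$$\Delta:=\bar f-(T-\mu'N)\le CL.$$

Call $\operatorname{dist}(x,\partial\Lambda)$ the *depth* of $x$. Let $\tau_r$ be the kinetic energy of the particles at depth less than $r$, and let $\nu_r$ be their expected number. For a unit lattice cell $Q$ carrying kinetic energy $T_Q$, Lemmas 1 and 2 give
$$\langle n_Q^2\rangle\le T_Q/\kappa+q^2,\qquad\text{and hence}\qquad\langle n_Q\rangle\le\tfrac12T_Q+C.\tag{3.2}$$

*Step 1: the fence.* Fix an integer $r\ge0$ with $2(r+4)<L$. Let $c$ range over the lattice points at depth $r+2$. For radii $t=(t_c)$ with $t_c\in[1,2]$, set
$$K_t=\bigcup_c\overline{B(c,t_c)} .$$
This compact set is connected and contains the whole contour at depth $r+2$. Let $U_t$ be the component of $\mathbb R^2\setminus K_t$ containing the points of depth greater than $r+4$. Then $U_t$ lies inside that contour. It is simply connected because $K_t$ is connected, and its boundary lies on the circles $\partial B(c,t_c)$.

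*Step 2: radii that avoid the particles.* For a configuration $X$ and $s\in[1,2]$, define
$$d_c(s,X)=\operatorname{dist}\big(s,\{1,2\}\cup\{|x-c|:x\in X\}\big),\qquad w_c=\frac{d_c}{\|d_c\|_{L^2(ds)}} .$$
Let $m_c$ be the number of particles in $B(c,2)$. Their distances to $c$ cut $[1,2]$ into at most $m_c+1$ intervals, of lengths $\ell_i$. Therefore
$$\|d_c\|_{L^2(ds)}^2=\tfrac1{12}\sum_i\ell_i^3\ge\frac1{12(m_c+1)^2}.$$

The function $d_c$ is 1-Lipschitz in $X$. Each derivative of $w_c$ is the orthogonal projection, in $L^2(ds)$, of the corresponding derivative of $d_c$ onto $w_c^\perp$, divided by $\|d_c\|$. Thus
$$\int w_c^2\,ds=1,\qquad\int w_c\nabla_Xw_c\,ds=0,\qquad\int|\nabla_Xw_c|^2\,ds\le12(m_c+1)^2 .$$
For $w(t,X)=\prod_cw_c(t_c,X)$ it follows that, for almost every $X$,
$$\int|\nabla_j(w\Psi)|^2\,dt=|\nabla_j\Psi|^2+|\Psi|^2\sum_c\int|\nabla_jw_c|^2\,ds .\tag{3.3}$$

*Step 3: localization.* Fix $t$ and freeze the particles outside $U_t$. The section $w\Psi$ vanishes whenever one of the remaining $n$ particles reaches $\partial U_t$. By Lemma 1(a), its components extend by zero to Dirichlet sections of the $\rho_n$-bundle in $\Lambda$. The kinetic energy of these particles is therefore at least $\bar E_n/L^2\ge\bar f+\mu'n$ times the squared norm.

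All particles at depth greater than $r+4$ lie in $U_t$. Those at depth less than $r$ lie outside it, and by (3.3) they contribute at least $\tau_r$ after integration in $t$. Summing (3.3) over $j$ and integrating over $X$ gives
$$T+12\sum_c\langle(m_c+1)^2\rangle\ge\tau_r+\bar f+\mu'(N-\nu_{r+4}).\tag{3.4}$$
If $2(r+4)\ge L$, then (3.4) holds with an empty sum, because $\nu_{r+4}=N$ and $\bar f\le0$.

*Step 4: averaging over the depth.* Each disc $B(c,2)$ is covered by 16 cells lying between depths $r$ and $r+4$, and these coverings have bounded overlap. By (3.2),
$$12\sum_c\langle(m_c+1)^2\rangle\le C_1(\tau_{r+4}-\tau_r)+CL,\qquad\nu_{r+4}\le\tfrac12\tau_{r+4}+CL(r+4).$$
Inserting this into (3.4), we get for every integer $r\ge0$
$$\Delta\le(C_1+\tfrac12)\tau_{r+4}-(C_1+1)\tau_r+CL(r+4).$$
We finish as in Widman's hole-filling argument. Take $r=4k$, multiply by $\lambda^k$ with $\lambda=(C_1+\frac12)/(C_1+1)<1$, and sum over $k\ge0$. The $\tau$ terms telescope to zero, since $\tau_0=0$ and $\tau_r\le T$. Hence $\Delta\le CL$. ∎

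**The lower bound.** By Proposition 3 and (3.1) with $\mu=2eN$,
$$E_N\ge\mu N+F(\mu)\ge eN^2-CN^{3/2}.$$

**The upper bound.** For $x\ge1$, the same two results with $\mu=2ex$ give
$$\min_n\big[(\bar E_n-en^2)+e(n-x)^2\big]=\bar F(2ex)+ex^2\le Cx^{3/2}.$$
Both terms in the bracket are nonnegative. So within $C_0x^{3/4}$ of $x$ there is an integer $n$ with $\bar E_n\le en^2+Cx^{3/2}$.

Apply this at $x\pm(2C_0+1)x^{3/4}$. For large $x$ we obtain integers $n_\pm=n_\pm(x)$ with
$$x^{3/4}\le\pm(n_\pm-x)\le Cx^{3/4},\qquad\bar E_{n_\pm}\le en_\pm^2+Cx^{3/2}.$$
In particular,
$$\bar E_{n_\pm}/x\le2en_\pm-ex+C\sqrt x.\tag{3.5}$$

Given a large $N$, let $n=n_-(N)$ and $\ell=\sqrt N-\sqrt n$, which is of order $N^{1/4}$. We distribute the particles as follows.

1. In a corner of a square of area $N$, place a square of area $n$ with $n$ particles. Its energy is at most $en+C\sqrt N$.
2. The L-shaped remainder contains $k\le2\sqrt N/\ell$ disjoint squares of side $\ell$, with $0\le N-n-k\ell^2\le2\ell^2$. Put $n_-(\ell^2)$ or $n_+(\ell^2)$ particles in each. By switching one square at a time, we can make their total $N'$ lie in $[k\ell^2-C\ell^{3/2},k\ell^2]$. By (3.5), their energy is at most $2eN'-ek\ell^2+Ck\ell\le ek\ell^2+C\sqrt N$.
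3. At most $C\sqrt N$ particles remain. Put each in its own unit square, in an added border of bounded width, at cost $2\pi^2$ each.

Lemma 1(b) gives $\bar E_N/(\sqrt N+C)^2\le eN+C\sqrt N$, which is the upper bound. Bounded $N$ are covered by $\bar E_N\le2\pi^2N\lceil\sqrt N\rceil^2$.

**Fixed total charge.** The lower bound passes to subrepresentations. For the upper bound, consider the simple objects occurring in powers of $t$, with an arrow $b\to c$ whenever $c\subset b\otimes t$. These objects generate a fusion subcategory, which is closed under duals [EGNO, §4.11]. So this finite graph is strongly connected.

If $r$ is a sufficiently large fixed multiple of its period, any two vertices in the same cyclic class are joined by a path of length $r$. Hence $c\subset b\otimes t^{\otimes r}$ whenever $b\subset t^{\otimes(N-r)}$ and $c\subset t^{\otimes N}$. Every constituent of $\rho_{N-r}$ therefore occurs in each nonzero charge sector of $\rho_N$.

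Placing the $r$ extra particles in a border bounds the Dirichlet energy of that sector, for large $N$, by
$$(\sqrt N+1)^2\big(\bar E_{N-r}/N+2\pi^2r\big)\le eN^2+O(N^{3/2}).$$
This argument also applies when $e=0$. Theorem A is proved. ∎

## 4. Proof of Theorem D

The minimizer is $\varrho_*=(\mu-V)_+/2e$, with $\mu$ fixed by $\int\varrho_*=1$. The minimum is $\mathcal E=\mu-\frac1{4e}\int(\mu-V)_+^2$.

Tile the plane by squares of side $\ell$ and let $V_Q=\inf_QV$. By (2.1), the energy of any state is at least
$$\mu N^2+\sum_Q\big\langle E_{n_Q}/\ell^2-N(\mu-V_Q)n_Q\big\rangle .$$
Terms with $V_Q\ge\mu$ are nonnegative. By Theorem A, each of the finitely many other terms is at least $-N^2\ell^2(\mu-V_Q)^2/4e-CN^{3/2}/\ell^2$. Divide by $N^2$, let $N\to\infty$, and then let $\ell\to0$. This gives the lower bound $\mathcal E$.

For the upper bound, use Lemma 1(b) with $n_Q=N\int_Q\varrho_*+O(1)$ in the finitely many squares meeting the support of $\varrho_*$. Then apply (2.2) and let $\ell\to0$.

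Finally, apply the lower bound, with the same $\mu$, to $V+s\varphi$ with $\varphi\in C_c(\mathbb R^2)$. The normalized densities $\varrho_N$ of approximate ground states satisfy
$$\mathcal E+s\int\varphi\varrho_N+o(1)\ge\mu-\frac1{4e}\int(\mu-V-s\varphi)_+^2=\mathcal E+s\int\varphi\varrho_*+O(s^2).$$
Let $N\to\infty$, and then let $s\to0$ from both sides. ∎

## 5. Proofs of Theorems E and C

Here $q=2$. We first prove a Hardy inequality for the collapse of a whole cluster.

**Lemma 4.** Let $d$ be the diameter of the configuration. Every Neumann state of $n\ge2$ particles in a square satisfies $\langle d^{-2}\rangle\le CT$.

*Proof.* By scaling, take the square to be $Q_0$. Consider all squares $R\subset Q_0$ of side $\ell=2^{-k}$, $k\ge0$, with corners in $(\ell/2)\mathbb Z^2$. Let $0<s\le1$. Since $E_n\ge\kappa$ and $|\nabla d|^2\le2$, the Neumann bound applied to $d^s\Psi$ gives
$$\kappa\int_{\mathcal C_n(R)}\ell^{-2}(d/\ell)^{2s}|\Psi|^2\le\int_{\mathcal C_n(R)}(d/\ell)^{2s}\big(2|\nabla\Psi|^2+4s^2d^{-2}|\Psi|^2\big).$$

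Sum over $R$. Each configuration lies in some $R$ with $\ell\le4d$. It lies in at most four squares of each size, and only if $\ell\ge d/\sqrt2$. So the weights $(d/\ell)^{2s}$ of these squares sum to at most $C'/s$, with $C'$ universal. Therefore
$$\frac\kappa{256}\langle d^{-2}\rangle\le\frac{2C'}sT+4C's\langle d^{-2}\rangle .$$
Here $\langle d^{-2}\rangle$ is finite because $\Psi$ vanishes near collisions. Choose $s$ to be a small multiple of $\kappa$. ∎

**Proof of Theorem E.** As in Schulz's fermionic proof [S], we use a dyadic Fefferman–de la Llave representation and separate high and low occupation.

Fix $L\ge1$. Tile the plane by squares of side $2^sL$, with $s$ uniform in $[0,1]$ and with a uniformly random rotation and translation. Summing over these squares and all their dyadic descendants, put
$$S=\sum_Q\frac{n_Q(n_Q-1)}{|Q|}.$$
Two points at distance $r$ share a square of side $\ell$ with probability $p(r/\ell)$, where $\int_{\mathbb R^2}p(|x|)\,dx=1$. Hence the average of $S$ over grids satisfies
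$$\mathbb E S=\frac1{\log2}\sum_{j\ne k}\int_0^{2L}p\Big(\frac{|x_j-x_k|}\ell\Big)\frac{d\ell}{\ell^3}\ \uparrow\ \frac W{\pi\log2}\qquad(L\to\infty).\tag{5.1}$$

Fix a grid and an integer $m\ge2$. Call a square *heavy* if $n_Q>m$. The *leaves* are the maximal non-heavy squares, excluding empty squares of the top generation. Put $Z=\sum_{\text{leaves}}n_Q^2/|Q|$. Since $N$ is fixed, whether $Q$ is a leaf is determined by the configuration outside $Q$. So Lemma 1(a) applies to leaves.

*Squares contained in leaves.* We claim that, for a Neumann state of $n\le m$ particles in a square, the dyadic subsquares contribute at most $C_mT$ to $\langle S\rangle$. For $n\le1$ they contribute nothing. For $n\ge2$, the subsquares containing all $n$ particles contribute at most $3n^2/d^2$, which Lemma 4 controls. All other subsquares lie in maximal subsquares with fewer than $n$ particles. These are disjoint, and Lemma 1(a) and induction on $n$ apply to them. This proves the claim. Summing over leaves, their total contribution is at most $C_mT$.

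*Heavy squares.* Let $H=\log_4N+2$. The function $\phi(x)=x^2(H-\log_4x)$, with $\phi(0)=0$, is nonnegative and convex on $[0,N]$. For a square $P$ with children $Q_1,\dots,Q_4$, Jensen's inequality gives
$$\sum_i\frac{\phi(n_{Q_i})}{|Q_i|}\ge\frac{16\,\phi(n_P/4)}{|P|}=\frac{\phi(n_P)+n_P^2}{|P|}.$$
Summing over heavy $P$ and telescoping, we obtain $\sum_{\text{heavy}}n_P^2/|P|\le HZ$.

*The bound on $Z$.* Every heavy square contains a minimal heavy square $P$. The children of such a $P$ are leaves and contribute at least $m^2/|P|$ to $Z$. Thus
$$\sum_{\text{leaves}}\frac1{|Q|}\le\frac N{L^2}+16\sum_{\text{heavy}}\frac1{|P|}\le\frac N{L^2}+\frac{64}3\cdot\frac Z{m^2}.$$
Theorem A gives $E_n\ge en^2-Cm^{3/2}$ for $n\le m$. By (2.1),
$$T\ge(e-Cm^{-1/2})\langle Z\rangle-Cm^{3/2}N/L^2 .$$

Combine the three estimates, average over grids and let $L\to\infty$. For large $m$,
$$\langle W\rangle\le\pi\log2\,\Big(\frac{\log_4N+2}{e-Cm^{-1/2}}+C_m\Big)T.\tag{5.2}$$
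Letting $N\to\infty$ and then $m\to\infty$ gives $\liminf h_N\log N\ge2e/\pi$.

Conversely, consider any $N$ points in $Q_0$. The grid squares of side $\ell\le1$ that meet $Q_0$ have total area at most $(1+3\ell)^2$. By Cauchy–Schwarz, this generation contributes at least $N^2(1-6\ell)-N/\ell^2$ to $S$. Summing over $N^{-1/2}\le\ell\le1$ and using (5.1),
$$W\ge\tfrac\pi2N^2(\log N-C).$$
Testing with Dirichlet states in $Q_0$ and using (2.2) gives $\limsup h_N\log N\le2e/\pi$. ∎

**Proof of Theorem C.** By Lemma 2, the constants above are uniform for $\alpha\in[\delta,1]$. In particular (5.2) gives $\langle W\rangle\le C_\delta(\log N)\,T$ for $N\ge2$. Also,
$$\sum_j\Big|\sum_{k\ne j}a(x_j-x_k)\Big|^2\le2NW .$$
Use an approximate minimizer for $\alpha$ as a trial function for $\alpha'$ in the magnetic description. The triangle inequality gives
$$\bar E_N(\alpha')^{1/2}\le\big(1+C_\delta\varepsilon\sqrt{N\log N}\big)\bar E_N(\alpha)^{1/2}.$$
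By (2.2) and Theorem A,
$$e(\alpha')\le\big(1+C_\delta\varepsilon\sqrt{N\log N}\big)^2\big(e(\alpha)+C_\delta N^{-1/2}\big).$$
Take $N=\lceil1/\varepsilon\rceil$, and then exchange the roles of $\alpha$ and $\alpha'$. Continuity at $0$ follows from $e(\alpha)\le C_2\alpha$ [LSe]. Evenness and periodicity give continuity on $\mathbb R$. ∎

## 6. The mean-field limit for point anyons

Let $G(\beta)$ and $\bar G(\beta)$ be the infima of $\mathcal G[v]$ subject to $\|v\|_2^2=\beta$, over $H^1(Q_0)$ and $H^1_0(Q_0)$ respectively. The functional is continuous on $H^1(Q_0)$, because convolution with $a$ maps $L^3(Q_0)$ to $L^\infty$.

**Theorem 5.** If $\alpha\downarrow0$ and $\alpha N\to\beta\in(0,\infty)$, then $\alpha E_N(\alpha)\to G(\beta)$ and $\alpha\bar E_N(\alpha)\to\bar G(\beta)$.

For $\|u\|_2=1$, write $\Pi_u=-i\nabla+\beta a*|u|^2$. Then
$$\alpha T=\alpha N\|D_1\Psi\|^2,\qquad\mathcal G[\sqrt\beta u]=\beta\Big(\|\Pi_uu\|^2+2\pi\beta\int|u|^4\Big).$$
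So we must compare $\|D_1\Psi\|^2$ with the last bracket.

### Upper bound

This half is due to [AGL]. We include the short proof to cover both boundary conditions.

Let $u$ be normalized and smooth on $\overline{Q_0}$, and compactly supported in the Dirichlet case. Put $a_R=a\,1_{|x|>R}$ and
$$R=N^{-2},\qquad\Phi=u^{\otimes N},\qquad J=\prod_{j<k}\min\{1,|x_j-x_k|/R\}^\alpha .$$
Then $\|J\Phi\|^2=1-O(N^2R^2)$. With $\zeta(x)=(x^\perp-ix)|x|^{-2}1_{|x|<R}$,
$$D_1(J\Phi)=J\Big(-i\nabla_1+\alpha\sum_{k\ge2}a_R(x_1-x_k)\Big)\Phi+\Xi,\qquad\Xi=\alpha J\Phi\sum_{k\ge2}\zeta(x_1-x_k).$$

Let $x_2,\dots,x_N$ be independent with law $|u|^2$. Uniformly in $x_1$, the sum $\alpha\sum_ka_R(x_1-x_k)$ has mean $\beta a*|u|^2(x_1)+o(1)$ and variance $O(\alpha^2N\log N)=o(1)$. So the first term equals $J\,(\Pi_uu)\otimes u^{\otimes(N-1)}+o(1)$ in $L^2$.

Since $\int|\zeta|^2(|x|/R)^{2\alpha}\,dx=2\pi/\alpha$ and $\int|\zeta|=O(R)$, Young's inequality gives
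$$\|\Xi\|^2\le2\pi\alpha N\int|u|^4+O(\alpha^2N^2R^2).$$
The cross term tends to zero. Indeed, $\Pi_uu$ is bounded, and for fixed $x_2,\dots,x_N$ the support of $\Xi$ has area at most $\pi NR^2$. This proves the upper bounds.

### Lower bound

Let $\Psi_N$ be symmetric, normalized, smooth on $\overline{Q_0}^N$ and zero near collisions, with $\|D_1\Psi_N\|\le C$. We follow the de Finetti strategy of [LNR]. The difficulty is to recover the quartic term, which comes from exponentially short distances, much like the "strange term" of Cioranescu and Murat.

*Step 1: a magnetic identity.* For $\Pi=-i\nabla+A$, put $B=\operatorname{curl}A$, $\Pi_\pm=\Pi^{(1)}\pm i\Pi^{(2)}$ and $j=\operatorname{Re}(\bar\psi\,\Pi\psi)$. Direct differentiation gives the Bogomolny identity
$$|\Pi_\pm\psi|^2=|\Pi\psi|^2\pm\big(B|\psi|^2-\operatorname{curl}j\big).\tag{6.1}$$
By approximation it holds in distributions when, locally, $\psi\in H^1$, $A\in L^\infty$ and $B\in L^2$.

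Fix $\chi\in C_c^\infty(Q_0)$ with $0\le\chi<1$. Define a smooth positive Hermitian matrix $M(x)$ and a vector $b(x)$ by
$$|M\xi|^2=(1-\chi)|\xi|^2+\chi|\xi_1+i\xi_2|^2\quad(\xi\in\mathbb C^2),\qquad b=-\tfrac12M^{-1}\nabla^\perp\chi .$$
Expand the square and use (6.1), together with $\int\chi\operatorname{curl}j=-\int\nabla^\perp\chi\cdot j$. This gives
$$\|(M\Pi+b)\psi\|^2-\|b\psi\|^2=\|\Pi\psi\|^2+\int\chi B|\psi|^2 .\tag{6.2}$$
The field of $D_1$ vanishes on the support of $\Psi_N$. With $M$ and $b$ evaluated at $x_1$, we therefore have
$$\|D_1\Psi_N\|^2=\|(MD_1+b)\Psi_N\|^2-\|b\Psi_N\|^2 .\tag{6.3}$$
We will pass to the limit on the right-hand side and then apply (6.2) again, now with a nonzero field.

*Step 2: compactness.* Write $Y=(x_2,\dots,x_N)$ and $\psi_Y=\Psi_N(\cdot,Y)$. The potential $A_Y=\alpha\sum_{k\ge2}a(\cdot-x_k)$ is bounded in $L^{3/2}(Q_0)$, uniformly in $Y$ and $N$. The diamagnetic and Sobolev inequalities give
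$$\|\nabla\psi_Y\|_{4/3}\le\|D_1\psi_Y\|_2+\|A_Y\|_{3/2}\|\psi_Y\|_{12}\le C\big(\|D_1\psi_Y\|_2+\|\psi_Y\|_2\big).$$
Since $W^{1,4/3}(Q_0)\subset H^{1/2}(Q_0)\subset L^4(Q_0)$,
$$\int\|\psi_Y\|_4^2\,dY\le C\int\|\psi_Y\|_{H^{1/2}}^2\,dY\le C.\tag{6.4}$$

Let $\gamma_N^{(k)}$ be the $k$-body reduced density matrices, normalized to trace one. The embedding $H^{1/2}\subset L^2$ is compact, so (6.4) makes $(\gamma_N^{(1)})$ relatively compact in trace norm.

Under this hypothesis the quantum de Finetti theorem [LNR, §2] gives a subsequence and a probability measure $\mathsf P$ on the unit sphere of $L^2(Q_0)$ such that, for every $k$,
$$\gamma_N^{(k)}\to\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mathsf P(u)\qquad\text{in trace norm.}$$
By lower semicontinuity of the $H^{1/2}$ bound, $\int\|u\|_4^2\,d\mathsf P\le C$.

*Step 3: convergence against test functions.* We claim that for $f\in C_c^\infty(Q_0;\mathbb C^2)$,
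$$\int\big|\langle f,(MD_1+b)\psi_Y\rangle\big|^2dY\to\int\big|\langle f,(M\Pi_u+b)u\rangle\big|^2d\mathsf P(u),\tag{6.5}$$
where the pairing on the right is distributional.

Integration by parts gives
$$\langle f,(MD_1+b)\psi_Y\rangle=\frac1{N-1}\sum_{k\ge2}\langle g_{x_k},\psi_Y\rangle,$$
where
$$g_y=-i\operatorname{div}(Mf)+\bar b\cdot f+\alpha(N-1)\,a(\cdot-y)\cdot Mf .$$
Define $g_y^\epsilon$ by replacing $\alpha(N-1)a$ with the bounded function $\beta a_\epsilon$. Uniformly in $y$, we have $\|g_y-g_y^\epsilon\|_{4/3}\le C\epsilon^{1/2}+o(1)$. By (6.4), this replacement changes the pairing by at most $C\epsilon^{1/2}+o(1)$ in $L^2(dY)$.

After the replacement, the left side of (6.5) becomes
$$\frac1{(N-1)^2}\sum_{k,l\ge2}\int\langle\psi_Y,g_{x_k}^\epsilon\rangle\langle g_{x_l}^\epsilon,\psi_Y\rangle\,dY.$$
The terms with $k=l$ contribute $O_\epsilon(1/N)$. Each other term is the expectation in $\gamma_N^{(3)}$ of one fixed bounded operator. So the expression converges to
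$$\int\Big|\int|u(y)|^2\langle g_y^\epsilon,u\rangle\,dy\Big|^2d\mathsf P(u).$$
The inner integral differs from $\langle f,(M\Pi_u+b)u\rangle$ by at most $C\epsilon^{1/2}\|u\|_4$. Letting $\epsilon\to0$ proves (6.5).

*Step 4: conclusion.* Choose an orthonormal basis $(f_m)$ of $L^2(Q_0;\mathbb C^2)$ consisting of test functions whose span is dense in $H^1_0$. Parseval's identity, Fatou's lemma and (6.5) give
$$\liminf\|(MD_1+b)\Psi_N\|^2\ge\int\sum_m\big|\langle f_m,(M\Pi_u+b)u\rangle\big|^2d\mathsf P(u).$$

For $u\in L^4$, Young's inequality gives $a*|u|^2\in L^4(Q_0)$. Thus $(a*|u|^2)u\in L^2$ and $(M\Pi_u+b)u\in H^{-1}$. Whenever the sum over $m$ is finite, this distribution lies in $L^2$ and the sum is its squared norm. As $M$ is invertible, $\mathsf P$-almost every $u$ lies in $H^1$.

We may now apply (6.2) with $B=2\pi\beta|u|^2$. Together with (6.3) and $\|b\Psi_N\|^2\to\int\|bu\|^2\,d\mathsf P$, this gives
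$$\liminf\|D_1\Psi_N\|^2\ge\int\Big(\|\Pi_uu\|^2+2\pi\beta\int\chi|u|^4\Big)d\mathsf P(u).$$
Letting $\chi\uparrow1$ proves the Neumann lower bound.

For Dirichlet states, extend by zero to a larger square and argue there. Then $\mathsf P$-almost every $u$ is an $H^1$ function vanishing outside $Q_0$, and so lies in $H^1_0(Q_0)$. ∎

## 7. Proof of Theorem B

We first remove the boundary condition in the functional. The analogous statement without the quartic term is in [CLR].

**Lemma 6.** $\liminf_{\beta\to\infty}G(\beta)/\beta^2\ge c_*$.

*Proof.* It suffices to consider Lipschitz functions $v$ with $\|v\|_2^2=\beta$ and $\mathcal G[v]=O(\beta^2)$. Applying $W^{1,1}\subset L^2$ to $|v|^3$ and using the diamagnetic inequality,
$$\int|v|^6\le C\|v\|_4^4\,\big\||v|\big\|_{H^1}^2\le C\beta^4 .$$

Use coordinates $(x,y)$, and put $\delta=\beta^{-3/4}$ and $\ell=\beta^{-1/8}$. Among $\lfloor\ell/\delta\rfloor$ disjoint horizontal strips of width $\delta$ in $\{y<\ell\}$, there is one, $\Sigma=\{s<y<s+\delta\}$, with
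$$\int_\Sigma\big(\delta^{-2}|v|^2+\delta^2|v|^6\big)\le C\frac\delta\ell\big(\delta^{-2}\beta+\delta^2\beta^4\big)\le C\beta^{15/8}.\tag{7.1}$$
Let $\eta(y)$ be $0$ below $\Sigma$, be $1$ above it, and be linear in between. On the rectangle $Q_0\cap\{y>s\}$ define
$$\omega(x,y)=\Big(2\pi\int_y^1(1-\eta(y')^2)|v(x,y')|^2\,dy',\ 0\Big).$$
This field vanishes above $\Sigma$ and has curl $2\pi(1-\eta^2)|v|^2$. By Hölder's inequality,
$$\int|\omega|^2|v|^2\le4\pi^2\int_0^1\Big(\int_s^{s+\delta}|v|^2\,dy\Big)^3dx\le4\pi^2\delta^2\int_\Sigma|v|^6 .$$

The field $a*|v|^2-a*|\eta v|^2-\omega$ is bounded and curl-free on the rectangle, so it equals $\nabla\theta$ for a Lipschitz function $\theta$. Put $v'=\exp(i\theta)\,\eta v$, extended by zero. Then
$$\big|(-i\nabla+a*|v'|^2)v'\big|=\big|(-i\nabla+a*|v|^2-\omega)(\eta v)\big| .$$
By (7.1) and the triangle inequality, $\mathcal G[v']\le\mathcal G[v]+o(\beta^2)$. The mass lost is at most $\ell^{1/2}\|v\|_4^2=o(\beta)$.

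The function $v'$ is Lipschitz, vanishes on the bottom side, and satisfies $|v'|\le|v|$. Repeating the construction on the other three sides produces a function in $H^1_0(Q_0)$. Hence $c_*(\beta-o(\beta))^2\le\mathcal G[v]+o(\beta^2)$. ∎

**Upper bound.** Fix $\beta>0$ and take $N=\lceil\beta/\alpha\rceil$. By (2.2) and Theorem 5,
$$\frac{e(\alpha)}\alpha\le\frac{\alpha\bar E_N(\alpha)}{(\alpha N)^2}\to\frac{\bar G(\beta)}{\beta^2}.$$
Taking the infimum over $\beta$ gives $\limsup e(\alpha)/\alpha\le c_*<\infty$.

**Lower bound.** Fix $0<c<c_*$. By Lemma 6 there is $K\ge0$ with $G(\beta)\ge c\beta^2-K$ for all $\beta$.

Fix $\mu>0$, and let $n=n(\alpha)$ minimize $E_n(\alpha)-\mu n$. By Lemma 2, $\alpha n\le\max\{\alpha,\mu/c_0\}$. Given any sequence $\alpha\downarrow0$, pass to a subsequence with $\alpha n\to\beta$. Use (3.1) and Theorem 5, or simply $E_n\ge0$ if $\beta=0$. We get
$$\liminf\Big(-\frac{\mu^2\alpha}{4e(\alpha)}\Big)\ge\liminf(\alpha E_n-\mu\alpha n)\ge c\beta^2-K-\mu\beta\ge-\frac{\mu^2}{4c}-K.$$
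Thus $\limsup_{\alpha\downarrow0}\alpha/e(\alpha)\le1/c+4K/\mu^2$. Let $\mu\to\infty$ and then $c\uparrow c_*$. This proves $e(\alpha)/\alpha\to c_*$.

**The inequality $c_*>4\pi$.** Let $v\in H^1_0(Q_0)$ have mass $\beta$. Rescale it, preserving its mass, to a function $\tilde v$ on a square $\Lambda$ of area $\beta$. Integrating (6.1) with $A=a*|\tilde v|^2$ gives
$$\frac{\mathcal G[v]}{\beta^2}=4\pi+\frac1{|\Lambda|}\int_\Lambda\Big(|\Pi_-\tilde v|^2+4\pi(|\tilde v|^2-1)^2\Big).$$
So $c_*\ge4\pi$.

Suppose equality holds, and take a minimizing sequence. The diamagnetic inequality gives $\mathcal G[v]\ge2\pi^2\beta$, so eventually $\beta>1$. Then $\Lambda$ contains at least $|\Lambda|/4$ disjoint unit squares. Selecting one and translating, we obtain functions $v_k$ on a fixed unit square $R$ with
$$\Pi_-v_k\to0\quad\text{and}\quad|v_k|^2\to1\qquad\text{in }L^2(R).$$

After a gauge transformation on $R$, the vector potentials are $a*(1_R|v_k|^2)$. They converge in $L^4(R)$ to $A=a*1_R$. Hence $(\partial_x-i\partial_y)v_k$ is bounded in $L^2(R)$, and by ellipticity $v_k$ is bounded in $H^1_{\rm loc}(R)$. A subsequence converges in $L^4_{\rm loc}$ to some $v\in H^1_{\rm loc}$ with $|v|=1$ and $\Pi_-v=0$.

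Since $|v|=1$, the vector $\bar v\,\Pi v$ is real. Therefore $|\Pi v|=|\Pi_-v|=0$, and $j=0$. Now (6.1) gives $B=0$ on $R$, whereas $B=2\pi$ there. This contradiction proves $c_*>4\pi$ and completes the proof of Theorem B. ∎

## References

[AGL] A. Ataei, T. Girardot, D. Lundholm, *Microscopic derivation of the stationary Chern–Simons–Schrödinger equation for almost-bosonic anyons*, arXiv:2504.17488.

[CLR] M. Correggi, D. Lundholm, N. Rougerie, *Local density approximation for the almost-bosonic anyon gas*, arXiv:1611.00942.

[EGNO] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, AMS, 2015.

[FHLS] R. L. Frank, T. Hoffmann-Ostenhof, A. Laptev, J. P. Solovej, *Hardy inequalities for large fermionic systems*, arXiv:2403.12640.

[GP] *Gross–Pitaevskii dynamics for almost-bosonic anyons*, arXiv:2612.16663.

[GR] T. Girardot, N. Rougerie, *Semiclassical limit for almost fermionic anyons*, arXiv:2101.04457.

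[LL] S. Larson, D. Lundholm, *Exclusion bounds for extended anyons*, arXiv:1608.04684.

[LNR] M. Lewin, P. T. Nam, N. Rougerie, *Derivation of Hartree's theory for generic mean-field Bose systems*, Adv. Math. 254 (2014).

[LQ] D. Lundholm, V. Qvarfordt, *Exchange and exclusion in the non-abelian anyon gas*, arXiv:2009.12709.

[LR] D. Lundholm, N. Rougerie, *The average field approximation for almost bosonic extended anyons*, J. Stat. Phys. 161 (2015).

[LSe] D. Lundholm, R. Seiringer, *Fermionic behavior of ideal anyons*, arXiv:1712.06218.

[LSo] D. Lundholm, J. P. Solovej, *Hardy and Lieb–Thirring inequalities for anyons*, Comm. Math. Phys. 322 (2013).

[S] M. R. Schulz, *Sharp constant in 2D critical fermionic Hardy inequality*, arXiv:2611.34845.

[V1] F. L. A. Visconti, *Average-field approximation for dilute almost-bosonic anyons*, arXiv:2507.01102.

[V2] F. L. A. Visconti, *Critical fermionic Hardy inequalities*, arXiv:2612.15229.
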